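\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Pic}{Pic}

\title[Gonality of Binary Curves]{A Power Saving for the Gonality of Binary Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every curve of sufficiently large genus $g$ over $\FF_2$, or over
any fixed finite field, has gonality at most $g-g^{1/15}$. The best bound in the
literature is $g$.
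\end{abstract}

\maketitle

\section{Introduction}

Let $C_{/\FF_q}$ be a curve of genus $g$. Its \textbf{gonality} $\gamma$ is the
least degree of a nonconstant function in $\FF_q(C)$. Over the algebraic closure
there is always a function of degree at most $(g+3)/2$ \cite{KL}, but it need
not be defined over $\FF_q$. Over $\FF_q$ itself, Riemann--Roch and a theorem of
F.~K.~Schmidt give
\[
  \gamma \le g+1 .
\]

Motivated by a question of van der Geer \cite{vdG}, Faber and Grantham
\cite{FG1} studied the supremum $N_q(g,\gamma)$ of the number of rational points
on a curve over $\FF_q$ of genus $g$ and gonality $\gamma$. The value $-\infty$
means that no such curve exists. They determined $N_2(g,\gamma)$ for $g\le 5$
and found, by an exhaustive computation, that no binary curve has genus~5 and
gonality~6. Table~\ref{tab:history} shows how this non-existence theorem has
been extended. For related computations, see \cite{HKL, DT}.

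\begin{table}[ht]
\begin{tabular}{c|c|c|c}
  $q$ & $g$ & $\gamma$ & Reference \\
  \hline\hline
  2 & 5 & 6 & \cite{FG1} \\
  any & 5 & 6 & \cite{FG2} \\
  any & $\ge 5$ & $g+1$ & \cite{FGH} \\
  \hline
  any & $\ge g_0(q)$ & $> g-g^{1/15}$ & Theorem~\ref{thm:main}
\end{tabular}
\caption{Ranges in which $N_q(g,\gamma)=-\infty$.}
\label{tab:history}
\end{table}

Having proved that $\gamma\le g$ for $g\ge5$, Faber, Grantham, and Howe asked
whether a curve of genus $g$ and gonality $g$ exists for every $g\ge 2$ and
every $q$ \cite[\S1]{FGH}. We show that the gonality falls short of the genus by
a power of $g$.

\begin{theorem}
\label{thm:main}
For every prime power $q$ there is a number $g_0(q)$ such that every curve of
genus $g\ge g_0(q)$ over $\FF_q$ has gonality at most $g-g^{1/15}$.
\end{theorem}

The theorem applies in particular to $q=2$. We have not computed $g_0(q)$ or
optimized the exponent. One would like the bound $g/2+o(g)$, or at least
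$(1-c)g$ for some $c>0$, and we prove neither. To save $k$, our method matches
up matrices of size at least $k\times k$ among about $q^g$ line bundles, so we
do not expect it to go beyond $k=\sqrt g$.

The proof is by contradiction. A line bundle $L$ and a set $S$ of places give a
configuration of subspaces $H^0(L-P)\subset H^0(L)$, one for each $P\in S$.
Section~\ref{sec:gen} collects the first consequences of having gonality close
to $g$. In Section~\ref{sec:persistent} we show that, under this assumption, the
configuration confines the linear functionals supported at other places of small
degree to a short list. In Section~\ref{sec:rigid} we prove the converse: every
functional on the list is supported on a divisor of small degree. Consequently,
an isomorphism between the configurations of two line bundles nearly respects
vanishing at places outside $S$. Section~\ref{sec:iso} makes this precise and
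shows that there are only $q^{o(g)}$ typical configurations. In
Section~\ref{sec:proof} we turn the resulting isomorphisms into automorphisms of
$C$, and we find too many of them.

Several ideas are borrowed. The functionals on our lists are analogues of the
deep holes of a code \cite{CM, ZW}. Playing an isolation property against the
pigeonhole principle is suggested by work on Littlewood's conjecture
\cite{CSD, EKL}. Section~\ref{sec:proof} uses Goppa's description of Gale
duality (see \cite{EP}), and it recovers a field from compatible linear and
multiplicative structures in the spirit of \cite{BT}. Besides Riemann--Roch and
Serre duality, the results that we quote are Weil's Riemann hypothesis, the
Sauer--Shelah lemma, and Stichtenoth's bound on automorphism groups.

A \textbf{curve} is smooth, proper, and geometrically irreducible, and a
\textbf{place} is a closed point. Divisors and line bundles are defined over
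$\FF_q$. We write line bundles additively, denote the canonical bundle by $K$,
and put $\chi(L)=\deg L+1-g$. We call $L$ \textbf{special} if $h^1(L)>0$. An
effective divisor is \textbf{reduced} if it has no repeated place. Random
choices are uniform and independent. The field $\FF_q$ is fixed, $g$ is large,
and implied constants depend only on $q$.

\section{Generalities on curves of large gonality}
\label{sec:gen}

Set
\[
  k=\lceil g^{1/15}\rceil,\qquad \mu=\lceil \log^5 g\rceil,\qquad M=k\mu .
\]
\textit{For the rest of the paper we assume that $C$ has gonality greater than
$g-k$.} By Serre duality,
\begin{equation}
\label{eq:H}
  h^0(L)\le 1 \ \text{ if } \chi(L)\le -k,\qquad
  h^1(L)\le 1 \ \text{ if } \chi(L)\ge k .
\end{equation}
Let $\pi_d$ be the number of places of degree $d$. The Weil bound gives
$q^d/2d\le\pi_d\le 2q^d/d$ for $\mu\le d\le 2g$. If $\deg L\ge0$ and
$\chi(L)\le k$, we may add a place of degree $2k-\chi(L)$ and apply
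\eqref{eq:H}. This gives the first of the following statements, and duality
gives the second:
\begin{equation}
\label{eq:middle}
  h^0(L)\le 2k+1 \ \text{ if } \chi(L)\le k,\qquad
  \min\{h^0(L),h^1(L)\}\le 2k+1 \ \text{ for all } L.
\end{equation}

For an effective divisor $D$ of degree at most $g$, let $\Pic_D$ be the group of
line bundles with a trivialization along $D$. A divisor prime to $D$ has a class
in $\Pic_D$. We have $\#\Pic^0_D\le hq^{\deg D}$, where $h=\#\Pic^0(C)$. Let
$\psi$ be a unitary character of $\Pic_D$ that is nontrivial on $\Pic_D^0$. By
Weil's theorem, its $L$-function is a polynomial of degree at most
$2g-2+\deg D$ whose inverse roots have absolute value at most $\sqrt q$
\cite[Ch.~9]{Rosen}. Hence
\begin{equation}
\label{eq:weil}
  |\EE\,\psi(P)|\le q^{-d/3}\qquad(\mu\le d\le 2g),
\end{equation}
where $P$ is a random place of degree $d$ outside any given set of at most $g^3$
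places that contains the support of $D$.

\begin{lemma}
\label{lem:count}
We have $\sum_{\deg P\le 2g}q^{-\deg P}=O(k)$ and $h=q^{g+O(k)}$. For
$d\le 2g$, there are at most $q^{d+O(k)}$ effective divisors of degree at most
$d$. For $k\le x\le g/2$, a random line bundle with $\chi=x$ is special with
probability $q^{-x+O(k)}$.
\end{lemma}

\begin{proof}
The first assertion is a sphere-packing bound. Put $e=\lfloor (g-k)/2\rfloor$.
Two distinct principal parts whose polar divisors have degree $e$ have distinct
classes in $H^1(\OO_C)$, since otherwise their difference would be the principal
part of a nonconstant function of degree at most $g-k$. So there are at most
$q^g$ of them.

Take a set of places of degree less than $\mu$ for which
$\lambda=\sum q^{-\deg P}$ is at most $k^2$. Give each reduced divisor $E$
supported on this set the weight $\prod_{P\le E}(q^{\deg P}-1)q^{-2\deg P}$. The
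total weight is at least $\exp(\lambda/3)$. The weighted mean of $\deg E$ is at
most $\mu\lambda\le k^3$, so at least half of the weight lies on divisors of
degree at most $2k^3$. Complete each of these by a place of degree $e-\deg E$
and count principal parts with the resulting polar divisors. This gives
$\exp(\lambda/3)\,q^{2e}/8g\le q^g$, so $\lambda=O(k)$. Adding places to the set
one at a time, we see that the sum over all places of degree less than $\mu$ is
$O(k)$. The remaining places contribute $O(\log g)$.

The number of effective divisors of degree at most $d$ is at most
\[
  q^d\prod_{\deg P\le d}(1-q^{-\deg P})^{-1}\le q^{d+O(k)} .
\]
Every class of degree $g$ is effective, and the places of degree $g-k-1$ lie in
distinct classes, so $h=q^{g+O(k)}$. Finally, \eqref{eq:H} shows that the
special bundles with $\chi=x$ correspond bijectively to the effective divisors
of degree $g-1-x$.
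\end{proof}

Call $L$ \textbf{free} if $h^1(L-E)=0$ for every effective divisor $E$ of degree
at most $\sqrt g$. By the lemma, a random line bundle with a given value of
$\chi$ in $[g^{5/6},g/2]$ is free with probability at least $1-q^{-\sqrt g}$.

\section{Persistent functionals}
\label{sec:persistent}

For an effective divisor $D$, let $V_D(L)\subset H^0(L)^*$ be the annihilator of
$H^0(L-D)$. The \textbf{norm} of $\xi\in H^0(L)^*$ is
\[
  \|\xi\|=\min\{\deg D:\xi\in V_D(L)\}.
\]
It is subadditive. Suppose that $L$ is free and that $D=\sum n_PP$ has degree at
most $\sqrt g/2$. Then
\[
  V_D(L)=H^0(L|_D)^*=\bigoplus V_{n_PP}(L).
\]
So each $\xi\in V_D(L)$ is a sum of \textbf{local components} $\xi_P$. Its norm
is attained by a unique divisor, and it equals $\sum\|\xi_P\|$.

\begin{definition}
Let $S$ be an effective divisor. A functional $\xi\in H^0(L)^*$ is
\textbf{$\ell$-persistent} along $S$ if it is nonzero on $H^0(L-B)$ for every
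$B$ such that $0\le B\le S$, $\chi(L-B)\ge\ell$, and $L-B$ is special. Write
$\cX_\ell(L,S)$ for the set of these functionals.
\end{definition}

This set is stable under nonzero scalars. It grows with $\ell$ and shrinks as
$S$ grows. For $0\le B\le S$, restriction maps $\cX_\ell(L,S)$ into
$\cX_\ell(L-B,S-B)$.

\begin{lemma}
\label{lem:small}
Let $\xi\in V_D(L)$ with $\deg D=\|\xi\|\le t$. Then either $D\le S$ or
$\xi\in\cX_{t+k}(L,S)$.
\end{lemma}

\begin{proof}
Suppose that $\xi$ kills $H^0(L-B)$, where $0\le B\le S$, $\chi(L-B)\ge t+k$,
and $L-B$ is special. By \eqref{eq:H}, we have $h^1(L-B-D)=h^1(L-B)=1$. So
$H^0(L-B)$ surjects onto $H^0((L-B)|_D)$, and therefore
\[
  H^0(L-\gcd(B,D))=H^0(L-B)+H^0(L-D).
\]
Thus $\xi\in V_{\gcd(B,D)}(L)$. By minimality, $D\le B\le S$.
\end{proof}

We now show that there are few persistent functionals, first when $\chi(L)$ is
not much larger than $\ell$ and then in general. In the next two statements,
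$M\le\ell\le\sqrt g$, the divisor $R$ is a sum of a given number, at least
$\ell^2\mu^3$, of random places of degree $\mu^2$, and $L$ is a random line
bundle with $\chi(L)=x$.

\begin{lemma}
\label{lem:window}
If $\ell\mu^2\log g\le x\le 2\ell\mu^2\log g$, then
$\#\cX_\ell(L,R)\le g^{4\ell\log g}$ with probability at least
$1-q^{-\ell\mu^2}$.
\end{lemma}

\begin{proof}
Put $d=\mu^2$ and write $x=\nu d+\ell'$ with $\ell\le\ell'<\ell+d\le 2\ell$.
Then $\frac12\ell\log g\le\nu\le 2\ell\log g$. Let $\rho$ be the proportion of
special bundles among those with $\chi=\ell'$, and put $p=\rho q^{-\ell'-1}$.
Lemma~\ref{lem:count} gives $p\ge q^{-5\ell}$.

A \textit{batch} consists of random places $P_i^0,P_i^1$ of degree $d$, for
$1\le i\le\nu$. For $v\in\{0,1\}^\nu$, put $B_v=\sum P_i^{v_i}$, and let
$\Sigma_v$ be the event that $L-B_v$ is special. On this event
$h^0(L-B_v)=\ell'+1$. Call $v$ and $v'$ \textit{distant} if they differ in at
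least $\nu/4$ coordinates.

\medskip
\noindent\textbf{Step 1.} We control the events $\Sigma_v$ for most $L$. Let $U$
and $U'$ be sums of $\lceil\nu/4\rceil$ and $\nu-\lceil\nu/4\rceil$ random
places of degree $d$, respectively. Put
\[
  \delta(L)=\EE_{U'}\bigl|\Pr\nolimits_U[L-U'-U\text{ is special}]-\rho\bigr| .
\]
Parseval's identity on $\Pic^0(C)$ and \eqref{eq:weil} give
$\EE_L\,\delta(L)\le q^{-\nu d/12}$. Hence $\delta(L)\le\rho^2/2$ except with
probability $q^{-x/15}$. Fix such an $L$. For distant $v,v'$, we may take for
$U$ a part of $B_{v'}$ that is independent of $B_v$. Thus
\[
  \rho/2\le\Pr[\Sigma_v]\le 3\rho/2,\qquad
  \Pr[\Sigma_v\cap\Sigma_{v'}]\le\rho\Pr[\Sigma_v]+\delta(L)\le 2\rho^2 .
\]

\medskip
\noindent\textbf{Step 2.} We show that a batch eliminates all but a few
functionals with constant probability. Let $I_v(\xi)$ be the indicator of the
event that $\Sigma_v$ holds and $\xi$ kills $H^0(L-B_v)$. Given $v,v'$, choose
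random $s\in H^0(L-B_v)$ and $s'\in H^0(L-B_{v'})$. For $w\in H^0(L)$, let
$c(w)$ be the probability that $\Sigma_v$ and $\Sigma_{v'}$ hold and $s+s'=w$.
If $\psi$ is a nontrivial additive character of $\FF_q$, then
\[
  \EE\, I_v(\xi)I_{v'}(\xi)=\sum_w c(w)\,\psi(\xi(w)).
\]

A nonzero section of $L$ vanishes at a random place of degree $d$ with
probability at most $\theta=2g/\pi_d$. Suppose that $s+s'=w\ne0$. If $s=w$, then
$w$ vanishes at all $\nu$ places of $B_v$. Otherwise, $w$ vanishes at the places
indexed by the coordinates where $v$ and $v'$ agree, and the nonzero section
$w-s$ vanishes at the remaining places of $B_{v'}$, which are independent of
$(B_v,s)$. So $c(w)\le 2\theta^\nu$. As $\sum c(w)\le1$, Parseval's identity
gives
\[
  \sum_\xi\bigl|\EE\, I_v(\xi)I_{v'}(\xi)-c(0)\bigr|^2
  \le 2q^{x+1}\theta^\nu\le 2q^{\ell'+1}(4gd)^\nu .
\]
These quantities depend only on the Hamming distance between $v$ and $v'$.
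Therefore, with at most
\[
  2(\nu+1)q^{\ell'+1}(4gd)^\nu p^{-4}\le g^{2\nu}
\]
exceptions, each $\xi$ satisfies $|\EE\, I_vI_{v'}-c(0)|\le p^2$ for all $v,v'$.

When $v=v'$ we have $c(0)\ge p/2$. When $v,v'$ are distant, separating the cases
$s=0$ and $s\ne0$ gives $c(0)\le 2p^2+\theta^{\nu/4}\le 3p^2$. The proportion of
pairs that are not distant is at most $\exp(-\nu/8)\le p^2$. So for an
unexceptional $\xi$, the average $I=2^{-\nu}\sum_v I_v(\xi)$ satisfies
$\EE\, I\ge p/4$ and $\EE\, I^2\le 5p^2$. By Cauchy--Schwarz,
$\Pr[I>0]\ge 1/80$.

\medskip
\noindent\textbf{Step 3.} The divisor $R$ contains at least $x\log g$
independent batches. The probability that some unexceptional $\xi$ is persistent
is therefore at most $q^{x+1}(79/80)^{x\log g}\le q^{-x}$. Finally,
$q^{-x/15}+q^{-x}\le q^{-\ell\mu^2}$.
\end{proof}

The Sauer--Shelah lemma \cite{Sauer, Shelah} says that a subset of $\{0,1\}^m$
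that does not project onto $\{0,1\}^w$ for any choice of $w$ coordinates has at
most $\sum_{i<w}\binom mi$ elements.

\begin{proposition}
\label{prop:list}
Let $Z$ be a reduced sum of places of degree $\mu$, and suppose that
$\ell\mu^3\le x\le\min\{\deg Z+\ell,\ g/2\}$. Then
$\#\cX_\ell(L,Z+R)\le q^{\ell\mu}$ with probability at least $1-q^{-\ell}$.
\end{proposition}

\begin{proof}
Put $x_0=\ell\mu^2\log g$ and $w=\lceil\ell\log^3g\rceil$. Choose
$0\le Z_1\le Z$ so that $L_0=L-Z_1$ satisfies $x_0\le\chi(L_0)<x_0+\mu$. There
are at most $g^w$ effective divisors $A\le Z_1$ with at most $w$ places, and
Lemma~\ref{lem:window} applies to each $L_0+A$. So with probability at least
$1-q^{-\ell}$, the bundle $L_0$ is nonspecial and $\#\cX_\ell(L_0+A,R)<2^w$ for
all such $A$.

As $L_0$ is nonspecial, $H^0(L)$ has a basis each of whose members lies in
$H^0(L_0+P)$ for some place $P\le Z_1$. Encode a functional by writing each of
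its values on this basis in binary, using at most $qg$ bits in all. Any $w$ of
the bits are determined by the restriction to some $H^0(L_0+A)$ as above. They
therefore take fewer than $2^w$ values on $\cX_\ell(L,Z+R)$. By the
Sauer--Shelah lemma, this set has at most $(qg)^w\le q^{\ell\mu}$ elements.
\end{proof}

\section{Rigid line bundles}
\label{sec:rigid}

We now fix the remaining parameters:
\[
  n=\Bigl\lfloor\frac{g}{M^2\mu^7}\Bigr\rfloor,\qquad j=n\mu,\qquad
  \Delta=n/\mu,\qquad y=M^6\mu^{17}.
\]
From here on, $S$ denotes the random divisor
\[
  S=Y+R+P_1+\dots+P_{2n},
\]
where $Y$ is a random place of degree $y$, $R$ is a sum of $4y^2\mu^3$ random
places of degree $\mu^2$, and the $P_i$ are random places of degree $\mu$. Up to
factors $g^{o(1)}$, the numbers $n$, $j$, and $\Delta$ have size $g^{13/15}$,
while $y$ has size $g^{2/5}$ and $\deg R$ has size $g^{4/5}$. The divisor $S$ is
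reduced with probability $1-o(1)$.

Throughout this section, $L$ is a random line bundle with a given value of
$\chi(L)$ satisfying $|\chi(L)-j|\le g^{5/6}$. Our goal is a converse to
Lemma~\ref{lem:small}.

\subsection{A first bound on the norm}

We will glue persistent functionals to obtain a functional on a line bundle of
degree much larger than $g$. Its restrictions along many linearly equivalent
divisors will coincide, and this will force it to have small norm.

\begin{proposition}
\label{prop:glue}
Put $\ell=2M^2\mu$ and $\epsilon=q^{-M^2}$. The probability that $S$ is reduced
and $\cX_\ell(L,S)$ contains a functional of norm greater than $\Delta$ is at
most $\epsilon$.
\end{proposition}

\begin{proof}
Suppose not. Whenever such a functional exists, choose one and call it
$\xi(L,S)$. Put $N=q^{\ell\mu}$, $r=20M^2\mu^6$, and $\kappa=M^4\mu^8$, so that
$(N/\epsilon)^r=q^{O(\kappa)}$.

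Let $m=\lfloor (j-2g^{5/6})/\mu\rfloor$. Write $P_1+\dots+P_{2n}=A+B+Z$, where
$A$ is the sum of the first $m$ places and $B$ is the sum of the next $m$. Then
$g^{5/6}\le\chi(L-A)\le\deg Z$. We call the ordered tuple $(P_1,\dots,P_{2m})$ a
\textit{label} and denote it by $(A,B)$. Let $\Lambda$ be the number of labels.

Call $(Y,L,A,B)$ \textit{admissible} if $S$ is reduced, $\xi(L,S)$ exists, the
bundles $L-A$ and $L-B$ are free, and each of the sets
\[
  \cX_\ell(L-A,Z+R),\quad \cX_\ell(L-B,Z+R),\quad
  \cX_\ell(L,S-Y),\quad \cX_\ell(L-Y,S-Y)
\]
has at most $N$ elements. This condition is symmetric in $A$ and $B$. By
Proposition~\ref{prop:list}, we may fix $Z$ and $R$ so that a proportion at
least $\epsilon/2$ of the tuples are admissible. Then for a proportion at least
$\epsilon/4$ of the places $Y$, at least $\epsilon h\Lambda/4$ of the triples
$(L,A,B)$ are admissible.

\medskip
\noindent\textbf{Step 1.} We construct long chains. Fix one of these places $Y$.
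Each admissible triple, with $\xi=\xi(L,S)$, defines a directed edge
\[
  \bigl(L-A,\ \xi|_{H^0(L-A)}\bigr)\longrightarrow
  \bigl(L-B,\ \xi|_{H^0(L-B)}\bigr)
\]
with label $(A,B)$. Here the vertices are isomorphism classes of pairs
consisting of a line bundle and a functional. At most $hN$ vertices occur. The
edges come in opposite pairs, and the edges leaving a given vertex have distinct
labels.

Put $\delta=\epsilon/16N$, and repeatedly delete any vertex with fewer than
$\delta\Lambda$ outgoing edges. This removes at most $\epsilon h\Lambda/8$
edges, so at least $\epsilon h/8$ vertices remain. Consider paths of length $r$
in the remaining graph, with labels $(A_i,B_i)$, such that each $A_i$ has at
most $M^3$ places in common with $B_{<i}=B_1+\dots+B_{i-1}$. At each step, this
requirement excludes a proportion at most $(rn^2/\pi_\mu)^{M^3}<\delta/2$ of the
labels. So there are at least $(\epsilon h/8)(\delta\Lambda/2)^r$ such paths.

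Now let $Y$ vary and average over the labels. We may fix the sequence
$(A_i,B_i)_{i\le r}$ so that it occurs for at least $h\pi_y\,q^{-O(\kappa)}$
pairs consisting of a place $Y$ and an initial vertex.

\medskip
\noindent\textbf{Step 2.} We glue along each chain. A path gives free line
bundles $G_0,\dots,G_r$ with $G_{i-1}+A_i=G_i+B_i=:L_i$. It also gives
functionals $\xi_i$ on $H^0(L_i)$ such that $\xi_i$ and $\xi_{i+1}$ agree on
$H^0(G_i)$.

Let $A_i'$ be the part of $A_i$ that is prime to $B_{<i}$, and put
$E_i=\sum_{t\le i}(A_t-A_t')$. Then $\deg(E_i+Y)\le rM^3\mu+y\le\sqrt g$. Set
\[
  \cL_i=G_0+A_1'+\dots+A_i',\qquad L_i'=L_i-E_i=\cL_i-B_{<i} .
\]
Since $A_i'$ and $B_{<i}$ are disjoint, there is an exact sequence
\[
  0\to G_{i-1}-E_{i-1}\to\cL_{i-1}\oplus L_i'\to\cL_i\to 0 .
\]
As $G_{i-1}$ is free, this sequence and its twist by $-Y$ remain exact on global
sections. Put $\cL=\cL_r$. By induction,
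\[
  H^0(\cL)=\sum_i H^0(L_i'),\qquad H^0(\cL-Y)=\sum_i H^0(L_i'-Y),
\]
and there is a unique functional $\Theta$ on $H^0(\cL)$ that agrees with $\xi_i$
on $H^0(L_i')$ for every $i$. We have $\deg\cL\ge 19g$. Since $L_1'=L_1$, we
also have
\begin{equation}
\label{eq:large}
  \|\Theta\|\ge\|\xi_1\|>\Delta .
\end{equation}

The labels are fixed, so $\cL$ determines all of the $L_i$. The functional
$\xi_i$ lies in the set $\cX_\ell(L_i,A_i+B_i+Z+R)$, which does not depend on
$Y$. Hence at most $hN^r$ pairs $(\cL,\Theta)$ arise as $Y$ and the path vary.
In the same way, $\cL-Y$ determines the bundles $L_i-Y$, and the restriction of
$\xi_i$ lies in $\cX_\ell(L_i-Y,A_i+B_i+Z+R)$. So at most $hN^r$ pairs
$(\cL-Y,\Theta|_{H^0(\cL-Y)})$ arise.

\medskip
\noindent\textbf{Step 3.} We move the glued functional. At most $N$ initial
vertices lie over a given $G_0$, so at least $h\pi_y\,q^{-O(\kappa)}$ distinct
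pairs $(\cL,Y)$ arise. For each of them choose one $\Theta$, and join the
\textit{upper} vertex $(\cL,\Theta)$ to the \textit{lower} vertex
$(\cL-Y,\Theta|_{H^0(\cL-Y)})$ by an edge marked $Y$. This bipartite graph has
at most $2hN^r$ vertices, and the edges at a given vertex have distinct marks.
Deleting vertices as before, we obtain a nonempty subgraph of minimum degree at
least $\pi_y\,q^{-O(\kappa)}$. Fix an upper vertex $(\cL,\Theta)$ of this
subgraph.

Let $\lambda=\lceil 4g/y\rceil$ and $b=\lambda y$, so that $4g\le b\le 5g$ and
$\lambda\kappa=o(\Delta)$. Consider a walk from $(\cL,\Theta)$ with marks
$Y_1,Y_1',\dots,Y_\lambda,Y_\lambda'$, and put $F=\sum Y_i$ and
$F'=\sum Y_i'$. Every line bundle along the walk contains $\cL-F$. So the walk
ends at a pair $(\cL-F+F',\Theta')$ for which $\Theta'$ agrees with $\Theta$ on
$H^0(\cL-F)$.

There are at least $\pi_y^{2\lambda}q^{-O(\lambda\kappa)}$ such walks. By the
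pigeonhole principle we fix the endpoint and the places $Y_i'$, and then we
forget the order of the $Y_i$. This leaves at least
\[
  \frac{\pi_y^{\lambda}\,q^{-O(\lambda\kappa)}}{hN^r\,\lambda!}
  \ge q^{\,b-g-o(\Delta)}
\]
divisors $F$ for which the pairs $(\cL-F,\Theta|_{H^0(\cL-F)})$ are all
isomorphic. In other words, there are a line bundle $G$ and sections
$s_F\in H^0(\cL-G)$ with divisor $F$ such that the functional
$w\mapsto\Theta(s_Fw)$ on $H^0(G)$ does not depend on $F$.

For $F_1\ne F_2$, it follows that $\Theta$ kills
$(s_{F_1}-s_{F_2})H^0(G)=H^0(\cL-E)$, where $E$ is the divisor of
$s_{F_1}-s_{F_2}$. As $\deg\cL-2b>2g-2$, any effective divisors $E,E'$ of degree
at most $b$ satisfy
\[
  H^0(\cL-E)+H^0(\cL-E')=H^0(\cL-\gcd(E,E')).
\]
So $\Theta\in V_D(\cL)$, where $D$ is the greatest common divisor of the
divisors of all the differences $s_{F_1}-s_{F_2}$. These differences lie in
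$H^0(\cL-G-D)$, whence $h^0(\cL-G-D)\ge b-g-o(\Delta)>g$. A line bundle with
$h^0>g$ is nonspecial, so
\[
  b-\deg D+1-g\ge b-g-o(\Delta).
\]
Thus $\|\Theta\|\le\deg D=o(\Delta)$, which contradicts \eqref{eq:large}.
\end{proof}

\subsection{A sharper bound}

To exclude functionals of intermediate norm, we need a supply of sections that
do not vanish anywhere on a given divisor.

\begin{lemma}
\label{lem:sieve}
Let $k\le x\le 2M^2\mu$, and let $D$ be an effective divisor with
$x+M/2\le\deg D\le g$. There are at least $q^{g-3M^2\mu}$ effective divisors $E$
of degree $g-1-x$ such that $\OO(E+D)$ has a section that vanishes at no place
of $D$.
\end{lemma}

\begin{proof}
Put $b=\lfloor M/10\rfloor$, and let $E_0$ be any place of degree $g-1-x-2b$.
For each effective $D'$ of degree at most $b$, we have $h^1(E_0+D-D')\le1$ by
\eqref{eq:H}. So there are at most $2g$ places $P$ for which $E_0+P+D-D'$ is
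special. By Lemma~\ref{lem:count}, we can choose $P$ of degree $2b$ so that this
happens for no $D'$. It suffices to show that $E=E_0+P$ has the required
property.

Put $z=\chi(E+D)\ge M/2$. By inclusion-exclusion, the number of suitable
sections is
\[
  \sum_{D'}(-1)^{\#D'}\bigl(q^{h^0(E+D-D')}-q\bigr),
\]
where $D'$ runs over the reduced divisors with $D'\le D$ and $\#D'$ is the
number of places in $D'$. (The constant terms sum to zero.) If $\deg D'\le b$,
then $h^0=z-\deg D'$. If $\deg D'\ge z+k$, then $h^0=1$ and the term vanishes.
In all other cases $1\le h^0\le z-\deg D'+3k+1$, by \eqref{eq:H} and
\eqref{eq:middle}. So the sum is at least
\[
  q^z\prod_{Q\le D}(1-q^{-\deg Q})\;-\;q^{b+O(k)}
  \;-\;q^{z+O(k)}\sum_{\deg D'>b}q^{-\deg D'} .
\]
The product is at least $q^{-O(k)}$ by Lemma~\ref{lem:count}. With
$\eta=1/\log g$, the last sum is at most
\[
  q^{-\eta b}\prod_{Q\le D}\bigl(1+q^{(\eta-1)\deg Q}\bigr)\le q^{-\eta b+O(k)} .
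\]
Indeed, $q^{\eta\deg Q}=O(1)$ when $q^{\deg Q}\le g^2$, and each of the at most
$g$ other places has $q^{(\eta-1)\deg Q}\le 1/g$. Since $k=o(\eta b)$, the first
term dominates.
\end{proof}

\begin{definition}
Given $S$, a line bundle $L$ is \textbf{rigid} if it is free and if, for every
integer $0\le t\le M^2\mu$, all members of $\cX_{t+k}(L,S)$ have norm at most
$t+M$.
\end{definition}

\begin{proposition}
\label{prop:rigid}
The probability that $S$ is reduced and $L$ is not rigid is at most
$2q^{-M^2}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:glue}, it remains to consider persistent functionals
with $t+M<\|\xi\|\le\Delta$. Fix $t$ and an effective divisor $D$ with
$t+M<\deg D\le\Delta$. Choose $x\in[t+k,\,t+k+\mu)$ with
$x\equiv\chi(L)\pmod\mu$.

By Serre duality, a functional $\xi\in V_D(L)$ of norm $\deg D$ is the image in
$H^1(K-L)$ of a generator $\beta$ of $(K-L+D)|_D$. The pair $(K-L+D,\beta)$ is
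an element $\alpha$ of $\Pic_D$. Let $\Omega\subset\Pic_D$ be the set of classes
$(\OO(E+D),\beta')$ such that $E$ is effective of degree $g-1-x$ and $\beta'$
extends to a global section.

Suppose that $0\le B\le S$, that $B$ is prime to $D$, and that
$\alpha+B\in\Omega$. Then $L-B$ is special and $\chi(L-B)=x$. Moreover, $\beta$
maps to zero in $H^1(K-L+B)$, which says that $\xi$ kills $H^0(L-B)$. So
$\xi\notin\cX_{t+k}(L,S)$. We show that such a $B$ almost always exists.

By \eqref{eq:H}, the divisors $E$ of Lemma~\ref{lem:sieve} are pairwise
inequivalent. So $\Omega$ has density $\omega\ge q^{-2\Delta}$ in its coset of
$\Pic_D^0$. If $\beta$ is chosen at random along with $L$, then $\alpha$ is
uniform in its own coset.

Extend $P_1,\dots,P_{2n}$ to an infinite random sequence, and let
$Q_1,Q_2,\dots$ be the subsequence of places prime to $D$. These are independent
and uniform among such places. If $S$ is reduced, then at most $\Delta=o(n)$ of
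$P_1,\dots,P_{2n}$ are discarded. Put $\nu=\lfloor n/2\rfloor$. Form $2^\nu$
divisors $B$ by taking one place from each pair $Q_{2i-1},Q_{2i}$ with
$i\le\nu$, and adding the next $(\chi(L)-x)/\mu-\nu$ places of the sequence.
This uses $(3/2+o(1))n$ places in all, so each $B$ satisfies $B\le S$ when $S$
is reduced.

Let $I$ be the proportion of these $B$ for which $\alpha+B\in\Omega$. For a
character $\psi$ that is nontrivial on $\Pic^0_D$, the bound \eqref{eq:weil}
gives $\EE\,|\psi(Q_1)+\psi(Q_2)|^2\le 3$. By Parseval's identity,
$\EE\,(I-\omega)^2\le\omega(3/4)^\nu$. Hence
$\Pr[I=0]\le q^{2\Delta}(3/4)^\nu$. There are $q^{O(\Delta)}$ choices for $t$,
$D$, and $\beta$, so the total probability of failure is at most
$q^{O(\Delta)}(3/4)^\nu\le\exp(-n/10)$. Adding the probability that $L$ is not
free completes the proof.
\end{proof}

\section{Isomorphic configurations}
\label{sec:iso}

Suppose that $S$ is reduced, and let $L,L'$ have the same degree. An
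\textbf{$S$-isomorphism} is a linear bijection $H^0(L)\to H^0(L')$ that carries
$H^0(L-P)$ onto $H^0(L'-P)$ for each place $P\le S$. It then does the same for
each effective $B\le S$. Note that $\cX_\ell(L,S)$ is determined by $\chi(L)$
and the subspaces $V_P(L)\subset H^0(L)^*$ for $P\le S$. The same remark applies
to any effective divisor $S'\le S$.

\begin{lemma}
\label{lem:few}
To each reduced $S$ one can attach a set of at most $q^{o(g)}$ $S$-isomorphism
classes, so that a random $L$ with $\chi(L)=j$ lies in one of them with
probability $1-o(1)$ over the choice of $L$ and $S$.
\end{lemma}

\begin{proof}
Let $Z=P_1+\dots+P_{n-k}$, which has degree $j-M$. Let $R_0$ be the sum of the
first $M^2\mu^3$ places of $R$. By Lemma~\ref{lem:count} and
Proposition~\ref{prop:list}, with probability $1-o(1)$ the divisor $S$ is
reduced, $L$ is free, $L-Z$ is nonspecial, and
\[
  \#\cX_M(L,Z+R_0)\le q^{M\mu},\qquad \#\cX_{2y}(L,Z+R)\le q^{2y\mu}.
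\]
We count the configurations $(V_P(L))_{P\le S}$ that arise from such $L$.

The spaces $V_P(L)$ with $P\le Z$ are independent, so we may identify $H^0(L)^*$
with $\FF_q^j$ in such a way that they become fixed coordinate subspaces. There
are then at most $q^{jM^2\mu^5}$ choices for the spaces with $P\le R_0$. These
determine $\cX_M(L,Z+R_0)$. By Lemma~\ref{lem:small}, that set contains a basis
of $V_P(L)$ for each remaining place $P\le S-Y$, which leaves at most
$q^{3jM\mu}$ choices for all of these spaces. Now $\cX_{2y}(L,Z+R)$ is
determined, and it contains a basis of $V_Y(L)$. This leaves at most
$q^{2y^2\mu}$ choices for $V_Y(L)$. Each of the three exponents is $o(g)$.
\end{proof}

For the rest of this section, let $L$ and $L'$ be rigid, and identify $H^0(L)$
with $H^0(L')$ by an $S$-isomorphism. Write $V_D$, $V_D'$ and $\|\cdot\|$,
$\|\cdot\|'$ for the subspaces and norms attached to $L$ and $L'$.
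Lemma~\ref{lem:small}, applied to $L'$, and the rigidity of $L$ give
\begin{equation}
\label{eq:quasi}
  \|\xi\|\le\|\xi\|'+M\qquad\text{whenever }\|\xi\|'\le M^2\mu .
\end{equation}
The same holds with the two norms exchanged.

\begin{lemma}
\label{lem:monomial}
Let $10M\le d\le 50M$. There are a permutation $\sigma$ of the places of degree
$d$ and an effective divisor $D$ of degree at most $2M$ such that
\[
  V'_P+V_D=V_{\sigma P}+V_D\qquad\text{for every place $P$ of degree $d$.}
\]
\end{lemma}

\begin{proof}
For the moment, allow $10M\le d\le 51M$. Let $\xi\in V'_P$ be nonzero, so that
$\|\xi\|\le d+M$, and let $\xi_Q$ be its local components for $L$. If they all
had norm less than $d-M$, then \eqref{eq:quasi} would give $\|\xi_Q\|'<d$ for
all $Q$. None of them would have a component at $P$ for $L'$, and neither would
their sum $\xi$. So one component has norm at least $d-M$, and the others have
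total norm at most $2M$.

The place $Q$ of the large component is the same for all nonzero $\xi\in V_P'$,
since otherwise a sum of two of them would have norm at least $2(d-M)>d+M$. Let
$a$ and $b$ be the largest integers with $a\deg Q\le d+M$ and $b\deg Q<d-M$. The
map $\xi\mapsto\xi_Q$ embeds $V'_P$ in $V_{aQ}/V_{bQ}$, so
\[
  d\le (a-b)\deg Q\le 2M+\deg Q .
\]
This forces $a=1$, and hence $d\le\deg Q\le d+M$.

Now let $d\le 50M$, and apply the same argument to $Q$ with $L$ and $L'$
exchanged. As $\|\xi-\xi_Q\|'\le 3M$, the large component of $\xi_Q$ for $L'$ is
at $P$. Hence $\deg Q=d$, and $Q$ determines $P$. So $P\mapsto Q$ is a
permutation $\sigma$, and $\xi\mapsto\xi_Q$ is an isomorphism
$V_P'\to V_{\sigma P}$.

Let $J_P=\{\xi-\xi_{\sigma P}:\xi\in V_P'\}$. It is a vector space of
functionals of norm at most $M$. If $\xi_1,\dots,\xi_e$ are nonzero members of
$e\le 2M+1$ distinct spaces $V'_P$, then $\|\sum\xi_i\|\le ed+M$ by
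\eqref{eq:quasi}. The large components account for $ed$ of this. So all elements
of a sum of at most $2M+1$ spaces $J_P$ have norm at most $M$. At each place, a
random element of such a sum has a component of the largest possible norm with
probability at least $1/2$. The sum therefore lies in $V_D$ for some $D$ of
degree at most $2M$.

Finally, suppose that the least common multiple of the divisors supporting all
the $J_P$ had degree greater than $2M$. Then the same would be true for some
collection of at most $2M+1$ of them, which we have just excluded. So one $D$ of
degree at most $2M$ serves for all $P$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Put $d_1=40M+1$ and $d_2=10M$, and note that they are coprime. In this section,
$A$ denotes a reduced sum of places of degree $d_1$, and $B$ denotes a reduced
sum of places of degree $d_2$. No such place occurs in $S$. We first produce
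$S$-isomorphisms that extend to sections with arbitrarily many poles, and then
we show that they come from automorphisms of $C$.

\subsection{Adding poles}

\begin{lemma}
\label{lem:family}
There are a reduced $S$ and a set $\cF$ of at least $q^{g-o(g)}$ isomorphism
classes of line bundles, all with the same $\chi=j+o(j)$, such that the
following hold.
\begin{enumerate}
\item For each $L\in\cF$ and each place $P$ of degree $d_1$, both $L$ and $L+P$
  are rigid.
\item For all $L,L'\in\cF$, there are a permutation $\sigma$ of the places of
  degree $d_1$ and, for every $A$, an $S$-isomorphism
  $u\colon H^0(L+A)\to H^0(L'+\sigma A)$. These are compatible as $A$ grows.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be a random line bundle with $\chi(G)=j$. By
Proposition~\ref{prop:rigid} and Lemma~\ref{lem:count}, with probability
$1-o(1)$ the divisor $S$ is reduced, $G$ is rigid, and $K-G+S+E$ is rigid for
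every effective $E$ of degree at most $50M$. By Lemma~\ref{lem:few}, we may fix
$S$ and find $q^{g-o(g)}$ such bundles $G$ that are all $S$-isomorphic. Choose
one of them, $G_0$, and identify each $H^0(G)$ with $H^0(G_0)$ by an
$S$-isomorphism.

For each $G$, Lemma~\ref{lem:monomial} gives a permutation $\sigma_G$ and a
divisor $D$ of degree at most $2M$ such that
\[
  H^0(G-D-\sigma_GP)=H^0(G-D)\cap H^0(G_0-P)\qquad(\deg P=d_1).
\]
There are at most $q^{O(M^2j)}=q^{o(g)}$ possibilities for $D$, the subspace
$H^0(G-D)$, and the subspaces $H^0(G-D-P)$ with $P\le D$. Passing to a subset of
size $q^{g-o(g)}$, we may assume that these data do not depend on $G$. Write
$W=H^0(G-D)$. Then the following subspaces of $W^*$ do not depend on $G$:
\begin{equation}
\label{eq:same}
  V_P(G-D)\ \text{ for } P\le S,\qquad
  V_{\sigma_GP}(G-D)\ \text{ for }\deg P=d_1 .
\end{equation}

Let $\cF$ consist of the bundles $L=K-G+D+S$. Then (1) holds. As $G$ is free,
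the cohomology sequence of the inclusion $K-G+D\to L+A$ reads
\[
  0\to H^0(L+A)\to\bigoplus_{P\le S+A}V_P(G-D)\to W^* .
\]
So $H^0(L+A)$ is the space of linear relations among these subspaces of $W^*$,
and $H^0(L+A-P)$ consists of the relations whose $P$-term is zero. This
description is compatible with enlarging $A$. Now (2) follows from
\eqref{eq:same}, with $\sigma=\sigma_{G'}\sigma_G^{-1}$.
\end{proof}

Fix $L,L'\in\cF$, along with $\sigma$ and $u$ as in the lemma.

\begin{lemma}
\label{lem:values}
There are an effective divisor $D$ of degree at most $2M$, a permutation $\tau$
of the places $Q$ of degree $d_2$, and $\FF_q$-linear isomorphisms
$v_Q\colon L|_Q\to L'|_{\tau Q}$ such that
\[
  (us)(\tau Q)=v_Q\bigl(s(Q)\bigr)
  \qquad\text{for all $A$ and all } s\in H^0(L+A-D).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:monomial} gives $D$ and $\tau$ with $V'_{\tau Q}+V_D=V_Q+V_D$.
For each functional $\beta'$ on $L'|_{\tau Q}$, there is thus a unique
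functional $\beta$ on $L|_{Q+D}$ such that $\beta'(us)=\beta(s)$ for all
$s\in H^0(L)$. The map that sends $\beta'$ to the $Q$-component of $\beta$ is an
isomorphism. Let $v_Q$ be its transpose.

It suffices to show that $\beta'(us)=\beta(s)$ for all $s\in H^0(L+A)$. As $L$
is nonspecial, we may assume that $A$ is a single place $P$. Apply
\eqref{eq:quasi} to the rigid bundles $L+P$ and $L'+\sigma P$. It shows that the
functional $\beta'\circ u-\beta$ on $H^0(L+P)$ has norm at most
\[
  (d_2+M)+(d_2+2M)<d_1 .
\]
This functional kills $H^0(L)$, so it lies in $V_P(L+P)$. Every nonzero member
of that space has norm $d_1$, so the functional is zero.
\end{proof}

\subsection{Recovering the multiplication}

Write $\FF_Q$ for the residue field at $Q$.

\begin{lemma}
\label{lem:field}
For each place $Q$ of degree $d_2$, there is an isomorphism of $\FF_q$-algebras
$w\colon\FF_Q\to\FF_{\tau Q}$ such that $v_Q(cz)=w(c)\,v_Q(z)$ for all
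$c\in\FF_Q$ and $z\in L|_Q$.
\end{lemma}

\begin{proof}
We claim that every class in $\Pic_Q$ of degree $e\in[0,2g]$ has the form $B-A$,
where $A$ and $B$ have at most $10g$ places each and avoid any given set of at
most $g^2$ places containing $Q$. Choose $a\in[g,2g]$ and $b$ with
$bd_2-ad_1=e$. Pick $a$ random places of degree $d_1$ and $b$ random places of
degree $d_2$ outside the given set. By \eqref{eq:weil} and Fourier inversion,
they represent the given class with probability $(1+o(1))/\#\Pic^0_Q$. The same
estimate holds conditionally on two specified places being equal. So almost all
representations have no repeated place, which proves the claim.

Let $c_1,c_2\in\FF_Q^\times$. By the claim, there are a nowhere vanishing
section $s_0$ of some $L+A_0-D-B_0$ and functions $f_1,f_2$ with
$\operatorname{div}f_i=B_i-A_i$ and $f_i(Q)=c_i$. We may take all the $A_i$ and
$B_i$ to be pairwise disjoint and prime to $Q$, and we may take $s_0$ to be
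independent of $c_1$ and $c_2$.

Each of $s_0$, $f_1s_0$, $f_2s_0$, and $f_1f_2s_0$ trivializes a bundle of the
form $L+A-D-B$. By Lemma~\ref{lem:values}, its image under $u$ is a nonzero
section of $L'+\sigma A-\tau B$, which has degree $\deg D$. Call the zero
divisors of these four images $E_0$, $E_1$, $E_2$, and $E_{12}$. The rational
function
\[
  \frac{u(s_0)\,u(f_1f_2s_0)}{u(f_1s_0)\,u(f_2s_0)}
\]
has divisor $E_0+E_{12}-E_1-E_2$. Its degree is at most $4M$, which is less than
the gonality, so it is constant.

Put $w(c)=v_Q(cs_0(Q))/v_Q(s_0(Q))$. This is an $\FF_q$-linear bijection with
$w(1)=1$. Evaluating the function above at $\tau Q$ gives
$w(c_1c_2)\in\FF_q^\times w(c_1)w(c_2)$. For fixed $c_1$, the linear bijections
$c\mapsto w(c_1c)$ and $c\mapsto w(c_1)w(c)$ are proportional at every point,
and so they are proportional. They agree at $c=1$, so $w$ is multiplicative.
\end{proof}

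\begin{proof}[Proof of Theorem~\ref{thm:main}]
Keep the notation above, and put $W=H^0(L-D)$. A basis of $W$ and its image
under $u$ define morphisms $\phi,\phi'\colon C\to\PP(W^*)$ whose images have
degree at most $2g$. Lemmas~\ref{lem:values} and~\ref{lem:field} show that
$\phi(Q)=\phi'(\tau Q)$ for every place $Q$ of degree $d_2$. As $L$ is free, the
closed points $\phi(Q)$ are distinct and have degree $d_2$. Since
$\pi_{d_2}>4g^2$, B\'ezout's theorem shows that $\phi$ and $\phi'$ have the same
image. Let $X$ be its normalization, and let $e$ and $e'$ be the degrees of the
two maps $C\to X$.

Let $F$ be the fiber of the first map that contains $Q$. It has degree $ed_2$,
and every member of $W$ that vanishes at $Q$ lies in $H^0(L-D-F)$. Hence
$h^0(L-D-F)=j+o(j)$ and $h^1(L-D-F)=(e-1)d_2$. By \eqref{eq:middle}, we have
$e=1$.

Let $E$ and $E'$ be the base divisors of $W\subset H^0(L)$ and
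$uW\subset H^0(L')$. These subspaces have codimension at most $2M$, so
$h^1(L-E)\ge\deg E-2M$, and similarly for $E'$. By \eqref{eq:middle}, both
divisors have degree at most $3M$. Since $\deg(L'-E')=e'\deg(L-E)$, we get
$e'=1$. Thus $\phi'=\phi\circ\alpha$ for some automorphism $\alpha$ of $C$, and
\[
  L'\cong\alpha^*(L-E)+E' .
\]

A curve of genus $g\ge2$ has $O(g^4)$ automorphisms \cite{Stichtenoth}. So for
fixed $L$, Lemma~\ref{lem:count} leaves at most $q^{O(M)}$ possibilities for
$L'$. But $L'$ was an arbitrary member of $\cF$, and $\#\cF\ge q^{g-o(g)}$. This
contradiction shows that $C$ has gonality at most $g-k\le g-g^{1/15}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} F.~Bogomolov and Y.~Tschinkel,
\textit{Reconstruction of function fields},
Geom. Funct. Anal. \textbf{18} (2008), 400--462.

\bibitem{CSD} J.~W.~S.~Cassels and H.~P.~F.~Swinnerton-Dyer,
\textit{On the product of three homogeneous linear forms and indefinite ternary
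quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{248} (1955),
73--96.

\bibitem{CM} Q.~Cheng and E.~Murray,
\textit{On deciding deep holes of Reed--Solomon codes},
Theory and Applications of Models of Computation, Lecture Notes in Comput. Sci.
4484, Springer, 2007.

\bibitem{DT} M.~Derickx and K.~Terao,
\textit{Computing class groups and gonalities of algebraic curves over finite
fields}, arXiv:2602.17417.

\bibitem{EKL} M.~Einsiedler, A.~Katok, and E.~Lindenstrauss,
\textit{Invariant measures and the set of exceptions to Littlewood's
conjecture}, Ann. of Math. (2) \textbf{164} (2006), 513--560.

\bibitem{EP} D.~Eisenbud and S.~Popescu,
\textit{The projective geometry of the Gale transform},
J. Algebra \textbf{230} (2000), 127--173.

\bibitem{FG1} X.~Faber and J.~Grantham,
\textit{Binary curves of small fixed genus and gonality with many rational
points}, J. Algebra \textbf{597} (2022), 24--46.

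\bibitem{FG2} X.~Faber and J.~Grantham,
\textit{Ternary and quaternary curves of small fixed genus and gonality with
many rational points}, Exp. Math.; arXiv:2010.07992.

\bibitem{FGH} X.~Faber, J.~Grantham, and E.~W.~Howe,
\textit{On the maximum gonality of a curve over a finite field},
Algebra Number Theory \textbf{19} (2025), no.~8; arXiv:2207.14307.

\bibitem{vdG} G.~van der Geer,
\textit{Curves over finite fields and codes},
European Congress of Mathematics (Barcelona, 2000), Progr. Math. 202,
Birkh\"auser, 2001.

\bibitem{HKL} Y.~Huang, K.~S.~Kedlaya, and J.~B.~Lau,
\textit{A census of genus 6 curves over $\FF_2$}, arXiv:2402.00716.

\bibitem{KL} S.~L.~Kleiman and D.~Laksov,
\textit{On the existence of special divisors},
Amer. J. Math. \textbf{94} (1972), 431--436.

\bibitem{Rosen} M.~Rosen,
\textit{Number Theory in Function Fields},
Grad. Texts in Math. 210, Springer, 2002.

\bibitem{Sauer} N.~Sauer,
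\textit{On the density of families of sets},
J. Combin. Theory Ser. A \textbf{13} (1972), 145--147.

\bibitem{Shelah} S.~Shelah,
\textit{A combinatorial problem; stability and order for models and theories in
infinitary languages}, Pacific J. Math. \textbf{41} (1972), 247--261.

\bibitem{Stichtenoth} H.~Stichtenoth,
\textit{\"Uber die Automorphismengruppe eines algebraischen Funktionenk\"orpers
von Primzahlcharakteristik, I}, Arch. Math. \textbf{24} (1973), 527--544.

\bibitem{ZW} J.~Zhang and D.~Wan,
\textit{On deep holes of elliptic curve codes}, arXiv:2207.12584.

\end{thebibliography}

\end{document}
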